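\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\spt}{spt}

\title{Unrectifiable measures with density in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Preiss's density theorem fails, for every homogeneous distance, in the Heisenberg groups $\HH^n$ with $n\ge2$ and in all non-Abelian Carnot groups of rank at least $4$. There is a measure with density one at every point of its support whose tangents are flat but almost nowhere unique. We also prove that the Marstrand--Mattila criterion holds in $\HH^n$ exactly in the dimensions $h\notin\{3,\dots,n+1\}$, and that $\R^n$ and $\HH^1$ are the only Carnot groups where it holds in all dimensions. In every Carnot group, a measure with flat complemented tangents is carried by intrinsic Lipschitz graphs, but these can be almost nowhere differentiable.
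\end{abstract}
\maketitle

A measure in Euclidean space is rectifiable as soon as it has a positive and finite density almost everywhere. This is the theorem of D.~Preiss~\cite{Preiss}. Its proof has two halves: the existence of the density forces all tangent measures to be flat, and flat tangents are unique by the Marstrand--Mattila criterion~\cite[Theorem~16.7]{Mattila}. The {\em density problem} asks whether the same theorem holds in Carnot groups. A.~Julia, S.~Nicolussi Golo and D.~Vittone~\cite{JNGV} discovered that, in these groups, an intrinsic Lipschitz graph may have no flat blow-up at all. Here we show that rectifiability can fail even when {\em all} blow-ups are flat, because they can rotate. This gives a negative answer to the density problem in $\HH^n$, $n\ge2$, whichever homogeneous distance is used.

\medskip

Let $\G$ be a Carnot group, identified with its Lie algebra $V_1\oplus\dots\oplus V_s$, with dilations $\delta_r$ and rank $m=\dim V_1$. We fix a homogeneous distance $d$, i.e., a left-invariant distance with $d(\delta_rp,\delta_rq)=r\,d(p,q)$. We write $\|p\|=d(0,p)$ and denote closed balls by $B(p,r)$. The {\em dimension} of a homogeneous subgroup $\PP$ is its Hausdorff dimension $\sum_jj\dim(\PP\cap V_j)$, and $Q$ is the dimension of $\G$. Given an integer $h\geq1$ and a Radon measure $\mu$, set
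\[
\mu_{p,r}(E)=r^{-h}\mu(p\,\delta_rE).
\]
The weak limits of $\mu_{p,r}$ along sequences $r\to0$ are the {\em tangents} of $\mu$ at $p$. A measure is {\em flat} if it is a Haar measure of an $h$-dimensional homogeneous subgroup. Following A.~Merlo~\cite{MerloMM}, we call $\mu$ {\em $\mathscr P_h^*$-rectifiable} if, for $\mu$-a.e.\ $p$,
\[
0<\liminf_{r\to0}\frac{\mu(B(p,r))}{r^h}\le\limsup_{r\to0}\frac{\mu(B(p,r))}{r^h}<\infty
\]
and all tangents at $p$ are flat. If moreover, for $\mu$-a.e.\ $p$, the tangents at $p$ all have the same support, then $\mu$ is {\em $\mathscr P_h$-rectifiable}. This is weaker than the usual notions of rectifiability in Carnot groups, see~\cite{AMdensity}. We say that the {\em Marstrand--Mattila criterion} holds in dimension $h$ if every $\mathscr P^*_h$-rectifiable measure is $\mathscr P_h$-rectifiable.

A homogeneous subgroup $\W$ is {\em complemented} if there is a homogeneous subgroup $\V$ with $\G=\W\V$ and $\W\cap\V=\{0\}$. Given such a splitting, a set $\Gamma$ is an {\em intrinsic Lipschitz graph}~\cite{FS} if, for some $c>0$,
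\begin{equation}\label{eq:lip}
d(p^{-1}p',\V)\ge c\,d(p,p')\qquad\text{for all }p,p'\in\Gamma.
\end{equation}
In this case $\Gamma=\Gamma_\phi=\{w\phi(w)\}$ for a map $\phi$ from a subset of $\W$ to $\V$. The {\em blow-ups} of $\Gamma$ at $p$ are the local Hausdorff limits of $\delta_{1/r}(p^{-1}\Gamma)$ along sequences $r\to0$. Intrinsic differentiability of $\phi$ means that there is only one blow-up and that it is a homogeneous subgroup.

\medskip

For the Kor\'anyi distance of $\HH^n$, V.~Chousionis and J.~Tyson~\cite{CT} proved that a positive and finite density can exist only for integer $h$. Its existence implies $\mathscr P_h$-rectifiability when $h=2n+1$, by the work of Merlo~\cite{MerloInv,MerloMM}. Together with~\cite{CMT,AMMM}, this gives Preiss's theorem in $\HH^1$ in all dimensions. A counterexample is known in the parabolic plane with the box norm~\cite{MMP}, but it depends on the shape of the ball: in the same plane and in the same dimension, the theorem is true for the Kor\'anyi norm. The Marstrand--Mattila criterion was studied in codimension one in~\cite{MerloMM}. G.~Antonelli and Merlo~\cite{AMMM} proved it when the tangents have a normal complement. They expected an extension to horizontal complements, and left open the case of general complemented tangents. Our main result is the following.

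\begin{Theorem}\label{thm:density}
Let $\G$ be a non-Abelian Carnot group of rank $m\ge4$, with any homogeneous distance, and let $h=Q-m+1$. If $\G=\HH^n$, $n\ge2$, then $h$ may be any integer with $3\le h\le n+1$. There is an $h$-Ahlfors regular measure $\mu$ on $\G$ such that
\begin{itemize}
\item[(a)] $\mu(B(p,r))/r^h\to1$ as $r\to0$, uniformly for $p\in\spt\mu$;
\item[(b)] at every $p\in\spt\mu$, all tangents of $\mu$ are flat;
\item[(c)] at $\mu$-a.e.\ $p$, uncountably many different subgroups occur as supports of tangents.
\end{itemize}
In particular, $\mu$ is not $\mathscr P_h$-rectifiable.
\end{Theorem}

The next two theorems settle the case of complemented tangents. Uniqueness of the tangent can fail, but the covering by Lipschitz graphs always holds.

\begin{Theorem}\label{thm:graph}
Let $\G$ be $\HH^1\times\R$ or the Engel group. There are a splitting $\G=\W\V$ and an intrinsic Lipschitz map $\phi:\W\to\V$ such that every blow-up of $\Gamma_\phi$, at every point, is a homogeneous subgroup complementary to $\V$, and yet $\phi$ is intrinsically differentiable almost nowhere. Moreover, $\Gamma_\phi$ is the support of an Ahlfors regular measure that is $\mathscr P_h^*$-rectifiable and not $\mathscr P_h$-rectifiable, where $h$ is the dimension of $\W$.
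\end{Theorem}

\begin{Theorem}\label{thm:cover}
Let $\mu$ be a $\mathscr P_h^*$-rectifiable measure on a Carnot group. Assume that, at $\mu$-a.e.\ point, the support of at least one tangent is complemented. Then $\mu$ is concentrated on countably many compact intrinsic Lipschitz graphs over subsets of $h$-dimensional subgroups.
\end{Theorem}

Combining these results with known theorems, we determine where the Marstrand--Mattila criterion is valid.

\begin{Theorem}\label{thm:MM}
\begin{itemize}
\item[(a)] The Marstrand--Mattila criterion holds in $\HH^n$ in dimension $h$ if and only if $h\le2$ or $h\ge n+2$.
\item[(b)] It holds in all dimensions in a Carnot group $\G$ if and only if $\G$ is Abelian or $\G=\HH^1$.
\end{itemize}
\end{Theorem}

Some comments precede the proofs.

\begin{Remark}
The first Heisenberg case of Theorem~\ref{thm:density} is $\G=\HH^2=\R^4\times\R$ with $h=3$. The proof shows that, at $\mu$-a.e.\ point, {\em every} vertical plane $\R a\times\R$ supports a tangent. These planes cover $\HH^2$. On the other hand, at a density point of a set satisfying~\eqref{eq:lip} with $\V\ne\{0\}$, all tangents avoid a fixed open cone. Hence $\mu$ vanishes on every intrinsic Lipschitz graph of positive codimension, hypersurfaces included.
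\end{Remark}

\begin{Remark}
The mechanism is easiest to see in $\HH^1\times\R$, with the splitting used in~\cite{JNGV}. There $\phi=(\phi_1,\phi_2)$ is a function of $(y,t)$, and the slope of its graph is $\partial_y\phi+\phi_1\partial_t\phi$. The example of~\cite{JNGV} has $\phi_1=0$. Take instead
\[
\phi=\rho\,\big(\beta\cos(t/\rho^2),\ \gamma\sin(t/\rho^2)\big),\qquad \beta\ll\gamma\ll1.
\]
The graph is almost flat at all scales and tends to $\W$ as $\rho\to0$. However, the second component of its slope is $\beta\gamma\cos^2(t/\rho^2)$, whose mean is not zero. By iterating we can steer the tangent plane on most of the surface, and in Theorem~\ref{thm:density} we steer it along a level set of the density. In the Engel group the corresponding effect is cubic. The construction of~\cite{JNGV} does not apply to our splitting of that group, because no nonzero element of $\V$ commutes with $\W$.

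The iteration is a form of convex integration in the spirit of J.~Nash~\cite{Nash}. The area generated by $\frac12$-H\"older oscillations was used by A.~Kozhevnikov~\cite{Koz} to build irregular vertical curves; see also~\cite{AY}. Perturbations adapted to the characteristic curves of an intrinsic graph appear in the work of A.~Naor and R.~Young~\cite{NY}. The proof of Theorem~\ref{thm:cover} reworks the touching-cylinder argument of Marstrand and Mattila~\cite[Chapter~16]{Mattila} so that no Lipschitz projection is needed. Projections along cosets were used for this purpose, in codimension one, in~\cite{MerloMM}.
\end{Remark}

\begin{Remark}
For $h\le2$ and $h\ge n+2$, Theorem~\ref{thm:MM} reduces the density problem in $\HH^n$ to the flatness of tangents. We do not address that question, nor the density problem in groups of rank $2$ or $3$.
\end{Remark}

The examples come from a single lemma, which is proved in the Appendix. It concerns a model group $\K$ of one of the following two types. In both, the last layer is spanned by a vector $T$, and we specify a set $\Omega\subset V_1\setminus\{0\}$ and a class of vector fields on $\Omega$, called {\em drifts}.
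\begin{itemize}
\item[(S)] Step $s=2$. Here $U$ is a Euclidean space with a skew form $\omega\ne0$, and $\K=U\times\R$ with
\[
(z,u)(z',u')=(z+z',u+u'+\tfrac12\omega(z,z')),\qquad T=(0,1).
\]
The set $\Omega\subset U\setminus\{0\}$ is open. A drift is a complete smooth vector field $v$ on $\Omega$ for which there is a smooth $e:\Omega\to U$ with
\begin{equation}\label{eq:drift}
\omega(e(a),a)=1,\qquad\omega(v(a),a)=\omega(v(a),e(a))=0.
\end{equation}
\item[(E)] Step $s=3$. Here $\K$ is the Engel group, i.e., $\R^4$ with weights $(1,1,2,3)$ and
\[
(y,q,p,t)(y',q',p',t')=(y+y',\,q+q',\,p+p'+qy',\,t+t'+py'+\tfrac12qy'^2).
\]
The first layer is spanned by $Y=\partial_y+q\partial_p+p\partial_t$ and $Z=\partial_q$, and $T=\partial_t$. We set $\Omega=Y+\R Z$. A drift is a field $v(Y+bZ)=w(b)^3Z$ with $w\in C_c^\infty(\R)$.
\end{itemize}
For $a\in V_1\setminus\{0\}$ define
\[
\iota_a(y,t)=\exp(ya+tT),\qquad \PP_a=\iota_a(\R^2),\qquad\sigma_a=(\iota_a)_\#\mathcal L^2 .
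\]
Thus $\sigma_a$ is a flat measure of dimension $s+1$, and measures on $\K$ are rescaled with this exponent. Let $\dd(\nu,\nu')$ be the infimum of those $\eps>0$ such that $|\int g\,d\nu-\int g\,d\nu'|\le\eps$ for all $1$-Lipschitz $g$ supported in $B(0,1/\eps)$. In any Carnot group, $\dd$ metrizes the weak convergence of Radon measures.

\begin{Lemma}\label{lem:main}
Let $v_1,v_2,\dots$ be drifts with flows $\Psi^j_\tau$, let $\eps_1,\eps_2,\ldots$ be positive numbers, and let $a_0\in\Omega$, with $a_0=Y$ in case {\rm(E)}. Then there exist
\begin{itemize}
\item a continuous, proper, injective $\Phi:\R^2\to\K$ with uniformly continuous inverse,
\item a continuous $\lambda:\R^2\to[\frac12,2]$ and uniformly continuous maps $a_j:\R^2\to\Omega$,
\item radii $\infty=R_0>R_1>R_2>\dots\to0$,
\end{itemize}
with the following properties. Put $\nu=\Phi_\#(\lambda\mathcal L^2)$ and $a_0(x)=a_0$, and let $O_j(x)$ be the set of points of $\Omega$ within distance $\eps_j$ of the $v_j$-orbit of $a_{j-1}(x)$.
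\begin{itemize}
\item[(i)] For all $x\in\R^2$, $j\ge1$ and $r\in[R_j,R_{j-1})$ there is $a\in O_j(x)$ with $\dd(\nu_{\Phi(x),r},\sigma_a)\le\eps_j$. For $r=R_j$ one can take $a=a_j(x)$; in particular $a_j(x)\in O_j(x)$.
\item[(ii)] For a.e.\ $x$, we have $|a_j(x)-\Psi^j_1(a_{j-1}(x))|\le\eps_j$ for all large $j$.
\item[(iii)] In case {\rm(E)}, $\Phi(x)\in\iota_{a_0}(x)\V$ for all $x$, where $\V=\{y=t=0\}$. The same holds in case {\rm(S)} if $\V\subset U$ is an isotropic subspace containing the values of all the $v_j$ and of the corresponding fields $e$.
\end{itemize}
\end{Lemma}

We shall take $\eps_j=\eps2^{-j}$ with $\eps$ small, and check that all the sets $O_j(x)$ lie in a compact set $A\subset\Omega$ independent of $\eps$. Then (i) has the following consequences. The measure $\nu$ is Ahlfors regular, with constants independent of $\eps$. Every tangent at $\Phi(x)$ equals $\sigma_a$ for some $a\in A$, and every cluster point $a$ of $(a_j(x))_j$ gives a tangent $\sigma_a$. By Ahlfors regularity, the blow-ups of $\spt\nu=\Phi(\R^2)$ are exactly the supports of the tangents.

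\medskip

To pass from $\K$ to other groups we lift measures. Let $\G'\subset\G$ be a homogeneous subgroup and $\pi:\G'\to\K$ a surjective homogeneous morphism whose kernel $\LL$ has dimension $h-s-1$. Fix a Haar measure on $\LL$. The {\em lift} of a Radon measure $\nu$ on $\K$ is defined by
\[
\int g\,d\widehat\nu=\int_\K\bar g\,d\nu,\qquad \bar g(\pi(p))=\int_\LL g(pl)\,dl .
\]
Lifting is weakly continuous, and $(\widehat\nu)_{p,r}$ is the lift of $\nu_{\pi(p),r}$ for $p\in\G'$. It turns $(s+1)$-Ahlfors regular measures into $h$-Ahlfors regular ones, and $\widehat\sigma_a$ is a Haar measure of $\pi^{-1}(\PP_a)$.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We first find $\pi:\G'\to\K$ as above, with $\K$ of type (S) and $\dim U=4$. Choose a nonzero linear function $\xi:V_2\to\R$, put $\omega=\xi([\cdot,\cdot])$ on $V_1$, and choose a four-dimensional $U\subset V_1$ on which $\omega\neq0$. Set
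\begin{equation}\label{eq:quotient}
\G'=U\oplus V_2\oplus\dots\oplus V_s,\qquad\pi(p_1+\dots+p_s)=(p_1,\xi(p_2)).
\end{equation}
The kernel has dimension $Q-m-2=h-3$. For $\G=\HH^n$ and $3\le h\le n+1$ we use instead the subgroup $\G'=\HH^2\times\R^{h-3}$ and its projection onto $\HH^2$. In both cases $U\subset V_1\cap\G'$ and $\pi$ is the identity on $U$. Define
\[
\ell(a)=1/\widehat\sigma_a(B(0,1)),\qquad a\in U\setminus\{0\}.
\]
This function is positive and $1$-homogeneous.

\medskip

{\bf Claim 1:} $\ell$ is locally Lipschitz.\\
Let $\LL'=\pi^{-1}(\R T)$. Conjugations preserve the Haar measure of this normal subgroup of $\G'$. Hence $\widehat\sigma_a$ is the image of a Haar measure of $\R\times\LL'$, independent of $a$, under $(y,l)\mapsto l\exp(ya)$. For $b\in U$ with $|b|<|a|$ we have
\[
l\exp(ya)\exp(yb)=l\,k(y)\exp(y(a+b))\qquad\text{with }k(y)\in\LL',
\]
and $(y,l)\mapsto(y,l\,k(y))$ preserves the measure. If $\|l\exp(ya)\|\le1$, then $|y|\le C/|a|$, so the displayed point has norm at most $1+C'|b|/|a|$. Therefore
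\[
\ell(a+b)\le(1+C'|b|/|a|)^h\,\ell(a),
\]
which proves the claim.

\medskip

By mollifying on the unit sphere we obtain smooth $1$-homogeneous functions $\ell_j$ on $U\setminus\{0\}$ and a constant $\Lambda\ge1$ such that
\[
|\log\ell_j-\log\ell|\le2^{-j},\qquad|\nabla\ell_j|\le\Lambda,\qquad\ell_j(a)\ge|a|/\Lambda.
\]
We now choose drifts $v_j$ tangent to the level sets of $\ell_j$.

\medskip

{\bf Case 1:} $\omega$ is nondegenerate on $U$. Identify $U$ with the quaternions in such a way that $\omega(a,b)=\langle\mathbf ia,b\rangle$. Put $\Omega=U\setminus\{0\}$ and $A=\{|\log\ell|\le3\}$, and take $a_0$ with $\ell(a_0)=1$. Every unit quaternion is a finite product of exponentials of nonzero elements of $\R\mathbf j+\R\mathbf k$. We can thus choose such elements $q_j$ so that the products $g_j=e^{q_j}\cdots e^{q_1}$ accumulate at every point of $S^3$. Set
\[
v_j(a)=q_ja-\frac{\langle\nabla\ell_j(a),q_ja\rangle}{\ell_j(a)}\,a .
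\]
By Euler's identity $v_j$ is tangent to the compact level sets of $\ell_j$, so it is complete. We have $\omega(v_j(a),a)=0$ because $\mathbf iq_j$ is purely imaginary. The linear forms $\omega(\cdot,a)$ and $\omega(\cdot,v_j(a))$ are independent, so the solution $e(a)$ of~\eqref{eq:drift} with least norm exists and is smooth. Hence $v_j$ is a drift. Its time-one flow multiplies the direction $\theta(a)=a/|a|$ on the left by $e^{q_j}$.

\medskip

{\bf Case 2:} $\omega$ has rank $2$ on $U$. Write $U=U'\oplus U''$, an orthogonal sum with $U''=\ker\omega\simeq\mathbb C$, and accordingly $a=a'+a''$. Put $\Omega=\{a'\ne0\}$. Every $U''$-valued field in $C_c^\infty(\Omega)$ is a drift. Where $|a'|<|a|/(2\Lambda^2)$ we have
\[
\langle\nabla\ell_j(a),a''\rangle\ge\ell_j(a)-\Lambda|a'|>0.
\]
Take $a_0$ with $\ell(a_0)=1$ and with $a_0'\ne0$ so small that this region contains
\[
A=\{a:|\log\ell(a)|\le3,\ |a'-a_0'|\le|a_0'|/2\}.
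\]
Let $v_j$ be the field
\[
ia''-\frac{\langle\nabla\ell_j(a),ia''\rangle}{\langle\nabla\ell_j(a),a''\rangle}\,a''
\]
multiplied by a cut-off function that equals $1$ on $A$ and is supported near $A$. Its flow preserves $\ell_j$ and $a'$. On orbits contained in $A$, its time-one flow multiplies $\theta(a)=a''/|a''|$ by $e^i$. In this case we put $g_j=e^{ij}$, and these points accumulate at every point of $S^1$.

\medskip

In both cases we apply Lemma~\ref{lem:main} with $\eps_j=\eps2^{-j}$. Since $\ell_j$ is constant on the orbits of $v_j$, an induction shows that, for $\eps$ small, $O_j(x)\subset A$ and
\begin{equation}\label{eq:level}
|\log\ell(a)-\log\ell(a_{j-1}(x))|\le2^{1-j}+C\eps_j\le3\cdot2^{-j}\qquad\text{for all }a\in O_j(x).
\end{equation}
In Case 2 the induction also uses $|a'-a_{j-1}(x)'|\le\eps_j$. By~\eqref{eq:level}, the functions $\ell\circ a_j$ converge uniformly to a uniformly continuous $\ell_\infty:\R^2\to[e^{-3},e^3]$. We define
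\[
\mu=(\ell_\infty\circ\Phi^{-1}\circ\pi)\,\widehat\nu .
\]
The weight is uniformly continuous on $\spt\widehat\nu$. Hence $\mu$ is Ahlfors regular and satisfies (b).

\medskip

{\bf Claim 2:} $\mu$ satisfies (a).\\
Let $r_i\to0$ and $\pi(p_i)=\Phi(x_i)$. By Lemma~\ref{lem:main}(i) and~\eqref{eq:level}, along a subsequence we have $\nu_{\Phi(x_i),r_i}\to\sigma_a$ and $\ell_\infty(x_i)\to\ell(a)$ for some $a\in A$. Thus $\mu_{p_i,r_i}\to\ell(a)\widehat\sigma_a$. This limit gives mass $1$ to $B(0,1)$ and, by homogeneity, no mass to the unit sphere. It follows that $\mu(B(p_i,r_i))/r_i^h\to1$ along the subsequence. Since the sequences were arbitrary, (a) holds.

\medskip

{\bf Claim 3:} $\mu$ satisfies (c).\\
By Lemma~\ref{lem:main}(ii), for a.e.\ $x$ and all large $j$,
\[
|g_j^{-1}\theta(a_j(x))-g_{j-1}^{-1}\theta(a_{j-1}(x))|\le C\eps_j .
\]
Hence $g_j^{-1}\theta(a_j(x))$ converges, and $\theta(a_j(x))$ accumulates at every point of $S^3$ in Case 1 and of $S^1$ in Case 2. Each cluster point $a$ of $(a_j(x))_j$ gives a tangent supported on $\pi^{-1}(\PP_a)$ at all points of $\pi^{-1}(\Phi(x))$. This subgroup determines $\theta(a)$ up to sign, and (c) follows.
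\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
The group $\HH^1\times\R$ is of type (S), with a basis $X,Y,Z$ of $U$ such that $\omega(X,Y)=1$ and $Z\in\ker\omega$. In this case let $\V=\R X+\R Z$, $\Omega=\{\omega(X,a)>0\}$ and $e(a)=X/\omega(X,a)$. In the Engel group let $\V=\{y=t=0\}$. In both cases put $a_0=Y$ and $\W=\PP_Y$, and denote by $b(a)$ the $Z$-coordinate of $a\in V_1$.

Consider the intervals
\[
J_j=\{|b|\le2-\tfrac32\,2^{-j}\}\subset I_j=\{|b|<2-2^{-j}\}.
\]
Choose $w_j\in C_c^\infty(\R)$ with sign $(-1)^j$ on $I_j$ and equal to zero elsewhere. After multiplying $w_j$ by a large constant, the time-one flow of $\dot b=w_j(b)^3$ maps $J_j$ into $\{(-1)^jb\ge1\}$. Apply Lemma~\ref{lem:main} to the drifts $v_j(a)=w_j(b(a))^3Z$, with $\eps_j=\eps2^{-j}$ and $\eps\le1/4$. By induction $b(O_j(x))\subset J_{j+1}$, and the other coordinates of the points of $O_j(x)$ stay within $1/4$ of those of $Y$. Hence all the sets $O_j(x)$ lie in a fixed compact set $A$ such that $\PP_a$ is complementary to $\V$ for every $a\in A$.

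By (iii), $\Phi(\R^2)=\Gamma_\phi$ for a map $\phi:\W\to\V$. All blow-ups of $\Gamma_\phi$ are of the form $\PP_a$ with $a\in A$. By (ii), for a.e.\ $x$ we have $(-1)^jb(a_j(x))\ge1/2$ for all large $j$. So at least two different subgroups occur at $\Phi(x)$ as blow-ups, and as supports of tangents of $\nu$.

It remains to check~\eqref{eq:lip}. By compactness there is $c\in(0,1)$ such that $d(w,\V)\ge4c\|w\|$ for all $w\in\PP_a$ and $a\in A$. Let $p\ne p'$ belong to $\Gamma_\phi$ and set $r=d(p,p')$. If $\eps$ is small enough, then (i) and Ahlfors regularity imply that $\delta_{1/r}(p^{-1}p')$, which has norm one, lies within $c/2$ of some $\PP_a$ with $a\in A$. Its distance from $\V$ is therefore at least $c$.
\end{proof}

In the next two proofs we use the Lebesgue density theorem. It holds for measures with positive lower and finite upper density by~\cite[Theorem~3.4.3]{HKST}.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
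By exhaustion, it suffices to find a compact intrinsic Lipschitz graph of positive measure inside any given Borel set of positive measure. By Egorov's theorem, such a set contains a compact set $K$ with $\mu(K)>0$ such that, for some $\Lambda$ and $r_0>0$,
\begin{gather}
\Lambda^{-1}r^h\le\mu(B(p,r))\le\Lambda r^h\qquad\text{for }p\in K,\ r\le r_0,\label{eq:AD}\\
\lim_{r\to0}\ \sup_{p\in K}\ \dd(\mu_{p,r},\mathcal F)=0.\label{eq:unif}
\end{gather}
Here $\mathcal F$ is the compact set of flat measures that give $B(0,1)$ a mass in $[\Lambda^{-1},\Lambda]$. Consequently there is $c_1>0$ with the following property. For every $M\ge2$, every $\rho$ small enough in terms of $M$, and every $p\in K$, there is an $h$-dimensional homogeneous subgroup $\PP$ such that
\begin{equation}\label{eq:bilateral}
\begin{array}{ll}
d(p',p\PP)\le\rho&\text{for all }p'\in K\cap B(p,3M\rho),\\
\mu(B(q,\rho/2))\ge c_1\rho^h&\text{for all }q\in p\PP\cap B(p,M\rho).
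\end{array}
\end{equation}
After a translation, $0$ is a density point of $K$ at which some tangent is supported on a subgroup $\W$ with a complement $\V$. For $E\subset\G$, let $\mm(E)$ be the outer Haar measure in $\W$ of $\{w\in\W:w\V\cap E\ne\emptyset\}$. Since $\G$ and $\V$ are unimodular, $\G/\V\simeq\W$ has a $\G$-invariant measure, which must be a Haar measure of $\W$. Thus $\mm$ is left-invariant, $\mm(\delta_rE)=r^h\mm(E)$, and $\mm(B(p,r))=c_0r^h$ with $0<c_0<\infty$.

Let $\PP$ be an $h$-dimensional homogeneous subgroup. If $\PP\cap\V=\{0\}$, then a dimension count gives $\PP\oplus\V=\G$, and hence $\PP\V=\G$. Otherwise $\PP+\V\ne\G$. In that case the equivariant map $\PP\to\G/\V$ is nowhere a submersion, so $\mm(\PP)=0$. By continuity of the projection onto $\G/\V$, small neighbourhoods of a compact subset of such a $\PP$ then have small $\mm$-measure.

\medskip

{\bf Claim 1:} for every $\eta>0$ there is $M\ge2$ such that each $h$-dimensional homogeneous subgroup $\PP$ satisfies at least one of the following:
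\begin{itemize}
\item[(A)] every coset $q\V$ with $\|q\|\le1$ meets $\PP\cap B(0,M-1)$;
\item[(B)] $\mm(\{q\in B(0,4M):d(q,\PP)\le3\})\le\eta M^h$.
\end{itemize}
Suppose that $\PP_M$ violates both, with $M\to\infty$. Along a subsequence, $\PP_M$ converges to an $h$-dimensional homogeneous subgroup $\PP$. If $\PP\cap\V\ne\{0\}$, we dilate by $1/M$ and find that (B) holds for large $M$. Otherwise there is $c>0$ such that $d(w,\V)\ge c\|w\|$ on $\PP_M$ for large $M$. Then $q\V$ meets $\PP_M$ at a point $w$, and $w^{-1}q\in\V$ gives $c\|w\|\le d(w^{-1},\V)\le\|q\|$. So (A) holds for large $M$. Both cases give a contradiction.

\medskip

{\bf Claim 2:} $\mm(K)>0$.\\
Let $c_2=\mm(\W\cap B(0,1))$, fix $\eta$ with $2^h\Lambda^2\eta<c_2/2$, and take $M$ from Claim~1. Let $R\to0$ along a sequence for which $\mu_{0,R}$ tends to a Haar measure of $\W$, and put $K'=K\cap B(0,2R)$. We have $\mu(B(0,2R)\setminus K)=o(R^h)$, so every point of $\W\cap B(0,R)$ is within $o(R)$ of $K'$. By~\eqref{eq:AD}, every point of $K'$ is within $o(R)$ of $\W$.

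Consider any $w\in\W\cap B(0,R)$ with $w\V\cap K=\emptyset$. Choose $p\in K'$ and $q=wv\in w\V$ at minimal distance $\rho>0$. Then $\rho=o(R)$ and $d(v,\W)=d(q,\W)=o(R)$, uniformly in $w$. Hence $\|v\|=o(R)$ and $\|p\|\le R+o(R)$. For small $R$ all the balls $B(p,M\rho)$ obtained in this way lie in $B(0,2R)$.

By the basic covering lemma, there are disjoint balls $B_i=B(p_i,M\rho_i)$ among them such that each $B(p,M\rho)$ meets some $B_i$ with $\rho\le2\rho_i$. Let $w_i\V$ be the coset associated with $B_i$, and let $\PP_i$ be given by~\eqref{eq:bilateral} for $p_i$ and $\rho_i$. Since $d(p,p_i)\le3M\rho_i$, the point $q\in w\V$ belongs to
\[
N_i=\{q'\in B(p_i,4M\rho_i):d(q',p_i\PP_i)\le3\rho_i\}.
\]
Therefore $c_2R^h\le\mm(K)+\sum_i\mm(N_i)$.

If $\PP_i$ satisfies (B), then $\mm(N_i)\le\eta(M\rho_i)^h\le\eta\Lambda\mu(B_i)$. If it satisfies (A), then $w_i\V$ contains a point $q'\in p_i\PP_i\cap B(p_i,(M-1)\rho_i)$. The ball $B(q',\rho_i/2)$ lies in $B_i$, and it misses $K$ by the minimality of $\rho_i$. By~\eqref{eq:bilateral},
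\[
\mm(N_i)\le c_0(4M\rho_i)^h\le c_0c_1^{-1}(4M)^h\mu(B_i\setminus K).
\]
Summing over $i$ gives $c_2R^h\le\mm(K)+\eta\Lambda^2(2R)^h+o(R^h)$, and the claim follows.

\medskip

Let $K_j$ be the compact set of those $p\in K$ such that $d(p^{-1}p',\V)\ge d(p,p')/j$ for all $p'\in K$ with $d(p,p')<1/j$. Put $K_\infty=K\setminus\bigcup_jK_j$.

\medskip

{\bf Claim 3:} $\mm(K_\infty)=0$.\\
Given $p\in K_\infty$, there are $p_j\in K$ with $r_j=d(p,p_j)\to0$ such that, along a subsequence, $\delta_{1/r_j}(p^{-1}p_j)\to v\in\V\setminus\{0\}$. By~\eqref{eq:unif} we may assume that $\mu_{p,r_j}$ tends to a Haar measure of a subgroup $\PP$. By~\eqref{eq:AD}, the sets $\delta_{1/r_j}(p^{-1}K)\cap B(0,5)$ lie within $o(1)$ of $\PP$. Hence $v\in\PP$, so $\mm(\PP)=0$ and
\[
\mm(K\cap B(p,5r_j))=o(r_j^h).
\]
Thus, for any $\eta>0$, each $p\in K_\infty$ is the centre of a ball of radius $r\le r_0$ with $\mm(K\cap B(p,5r))\le\eta\,\mu(B(p,r))$. The $5r$-covering lemma gives $\mm(K_\infty)\le C\eta$, which proves the claim.

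\medskip

By Claims 2 and 3, some $K_j$ has a compact subset $E$ of diameter less than $1/j$ with $\mm(E)>0$. This set satisfies~\eqref{eq:lip}. The $5r$-covering lemma and~\eqref{eq:AD} give $\mm(E)\le5^hc_0\Lambda\,\mu(E)$, so $\mu(E)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MM}]
(a) For $3\le h\le n+1$ the criterion fails by Theorem~\ref{thm:density}, and for $h\geq2n+2$ it is trivial. Recall that a homogeneous subgroup of $\HH^n$ either is horizontal, of dimension at most $n$, or contains the centre.

Let $h\le2$ and let $\mu$ be $\mathscr P_h^*$-rectifiable. At a.e.\ $p$ the set of tangents is connected, being the limit set of the precompact curve $r\mapsto\mu_{p,r}$. So either all tangents at $p$ are supported on the centre, or all are horizontal. Restrict $\mu$ to the Borel set of points of the second kind; this leaves the tangents unchanged at a.e.\ such point. Horizontal subgroups have normal complements, and by~\cite[Theorem~1.1]{AMMM} a $\mathscr P^*_h$-rectifiable measure whose tangents have normal complements is $\mathscr P_h$-rectifiable.

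Let $n+2\le h\le2n+1$. Every $h$-dimensional homogeneous subgroup contains the centre and has codimension at most $n$, so it has a horizontal complement~\cite[Lemma~3.26]{FSSC}. Hence Theorem~\ref{thm:cover} applies, and it gives graphs with $\V$ horizontal. By~\cite[Theorems~1.5 and~1.1]{Vittone}, each of them is contained in the graph of an intrinsic Lipschitz map $\phi:\W\to\V$, and $\phi$ is intrinsically differentiable almost everywhere on $\W$.

Define $\mm$ as in the previous proof. On $\Gamma_\phi$ it is the image of the Haar measure of $\W$. For $p\in\Gamma_\phi$, condition~\eqref{eq:lip} shows that every coset of $\V$ meeting $B(p,cr)$ meets $\Gamma_\phi$ inside $B(p,r)$. Thus $\mm(\Gamma_\phi\cap B(p,r))\ge c_0c^hr^h$. Since $\mu$ has finite upper density, the $5r$-covering lemma shows that $\mu\ll\mm$ on $\Gamma_\phi$. Therefore $\mu$-a.e.\ $p\in\Gamma_\phi$ is both a density point of $\Gamma_\phi$ and a point of differentiability. The support of each tangent at such a point is an $h$-dimensional subgroup of the unique blow-up of $\Gamma_\phi$, so it equals that blow-up.

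\medskip

(b) The criterion holds in Abelian groups by~\cite[Theorem~16.7]{Mattila}, and in $\HH^1$ by~(a). Let $\G$ be any other Carnot group. If $m\ge3$, then~\eqref{eq:quotient} with $\dim U=3$ maps a subgroup of $\G$ onto $\HH^1\times\R$. If $m=2$, then the step is at least $3$. The quotient of $\G$ by the sum of a hyperplane of $V_3$ and of all higher layers has layers of dimensions $2,1,1$, so it is the Engel group. In either case, the lift of the measure of Theorem~\ref{thm:graph} has flat tangents with almost nowhere unique support.
\end{proof}

\section*{Appendix}
Here we prove Lemma~\ref{lem:main}. The map $\Phi$ will be a uniform limit of smooth surfaces ruled by horizontal curves. We write $x=(y,t)$ for points of $\R^2$, and we read derivatives of $\K$-valued maps in the Lie algebra by left translation.

A {\em ruled surface} is a smooth injective map $\Phi:\R^2\to\K$ such that
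\begin{itemize}
\item $\Phi(y,t+1)=\Phi(y,t)\exp T$, and $\Phi=\iota_{a_0}$ for large $|y|$;
\item the $T$-component $\lambda$ of $\partial_t\Phi$ satisfies $\frac12<\lambda<2$;
\item there is a smooth field $D=\partial_y+c\,\partial_t$ with $|c|<1$ such that the {\em direction} $a=D\Phi$ takes values in $\Omega\subset V_1$.
\end{itemize}
In case (E) we also require $\Phi(y,t)=(y,q(y,t),p(y,t),t)$. The derivative of such a map is $(dy,\,dq,\,dp-q\,dy,\,dt-p\,dy)$, so the conditions on $\lambda$ and $D$ amount to $|p|<1$ and
\begin{equation}\label{eq:engel}
\lambda=1,\qquad c=p,\qquad q=Dp,\qquad a=Y+(Dq)Z .
\end{equation}

The functions $\lambda,c,a$ are $1$-periodic in $t$ and constant for large $|y|$. They are therefore uniformly continuous, with compact range. Moreover, $\Phi$ is at bounded distance from $\iota_{a_0}$. By compactness and injectivity,
\[
\gap(\Phi,\delta)=\inf\{d(\Phi(x),\Phi(x')):|x-x'|\ge\delta\}>0\qquad\text{for all }\delta>0.
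\]
We associate with $\Phi$ the measure $\nu=\Phi_\#(\lambda\mathcal L^2)$ and abbreviate $\nu_{\Phi(x),r}$ to $\nu_{x,r}$. We use the same notation for any continuous pair $(\Phi',\lambda')$ with $\lambda'>0$, and we set
\[
\dist(\Phi,\Phi')=\sup_x\big(d(\Phi(x),\Phi'(x))+|\lambda(x)-\lambda'(x)|\big).
\]

\medskip

{\bf Claim 1:} given a ruled surface $\Phi$ and $r_*,\eps>0$, there is $\delta>0$ such that $\dist(\Phi,\Phi')\le\delta$ implies $\dd(\nu'_{x,r},\nu_{x,r})\le\eps$ for all $x$ and all $r\ge r_*$.

The point $\delta_{1/r}(\Phi'(x)^{-1}\Phi'(x'))$ is obtained from $\delta_{1/r}(\Phi(x)^{-1}\Phi(x'))$ by multiplying on the left and on the right by elements of norm at most $\delta/r_*$. Write the integrals of a test function against $\nu_{x,r}$ and $\nu'_{x,r}$ as integrals with respect to $r^{-s-1}dx'$. The two integrands are uniformly close when $\delta$ is small. Since $\Phi$ is at bounded distance from $\iota_{a_0}$, they vanish outside a set of Lebesgue measure at most $C(\Phi,r_*,\eps)\,r^{s+1}$. The claim follows.

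\medskip

We say that $\Phi$ is {\em $(\eta,\delta)$-flat} if, whenever $|x-x'|\le\delta$ and $|\tau|\le\delta$,
\begin{gather}
|a(x)-a(x')|+|\lambda(x)-\lambda(x')|\le\eta,\label{eq:flat1}\\
d\big(\Phi(x)\exp(\lambda(x)\tau T),\ \Phi(x+(0,\tau))\big)\le\eta|\tau|^{1/s}.\label{eq:flat2}
\end{gather}

{\bf Claim 2:} for every compact $A\subset\Omega$ and $\eps>0$ there is $\eta>0$ with the following property. Let $\Phi$ satisfy the definition of a ruled surface, except possibly injectivity. Assume that its direction lies in $A$, that it is $(\eta,\delta)$-flat, and that $\gap(\Phi,\delta/2)\ge\gamma>0$. Then $\Phi$ is injective and
\[
\dd(\nu_{x,r},\sigma_{a(x)})\le\eps\qquad\text{for all $x$ and all }r\le r_*,
\]
where $r_*>0$ depends only on $A,\eps,\delta,\gamma$.

Fix $x=(y,t)$ and let $\xi\mapsto(y+\xi,t(\xi))$ be the integral curve of $D$ through $x$. Introduce global coordinates $(\xi,\tau)$ by
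\[
x'=(y+\xi,\ t(\xi)+\tau/\lambda(x)),\qquad\text{so that}\qquad d\xi\,d\tau=\lambda(x)\,dx'.
\]
Assume $|x'-x|\le\delta/2$. Since $|c|<1$, the arc of the integral curve between the parameters $0$ and $\xi$ stays within $\delta$ of $x$, and $|\tau|/\lambda(x)\le\delta$. The image of this arc is a horizontal curve whose velocity is within $\eta$ of $a(x)$. Dilate it by $1/|\xi|$ and use the Lipschitz dependence of solutions of ordinary differential equations on the data. We find that its endpoint is within $C\eta^{1/s}|\xi|$ of $\Phi(x)\exp(\xi a(x))$. Now apply~\eqref{eq:flat2} at the endpoint. By~\eqref{eq:flat1} and because $T$ is central,
\begin{equation}\label{eq:chart}
d\big(\Phi(x)^{-1}\Phi(x'),\ \iota_{a(x)}(\xi,\tau)\big)\le C\eta^{1/s}(|\xi|+|\tau|^{1/s}),
\end{equation}
with $C$ depending only on $A$. For small $\eta$ this implies $|\xi|+|\tau|^{1/s}\le C'd(\Phi(x),\Phi(x'))$. Together with the bound on the gap, it shows that $\Phi$ is injective.

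Take $r_*$ so small that $r_*/\eps<\gamma$ and that, for $r\le r_*$, the region $\{|\xi|+|\tau|^{1/s}\le C'r/\eps\}$ lies in $\{|x'-x|\le\delta/2\}$. Only this region contributes when a test function supported in $B(0,1/\eps)$ is integrated against $\nu_{x,r}$ or against $(\sigma_{a(x)})_{0,r}=\sigma_{a(x)}$. By~\eqref{eq:flat1} and~\eqref{eq:chart}, the two integrals differ by at most $C(A,\eps)\eta^{1/s}$. This proves the claim.

\medskip

The next claim is the basic step of the iteration. Define a $2\pi$-periodic function $\psi$ by
\[
\psi=2\cos^2\quad\text{in case (S)},\qquad\psi=g\,(gg')'\ \text{ with }g=\cos-2\quad\text{in case (E)}.
\]
In both cases $\psi$ has mean value $1$. In case (E) this holds because, after an integration by parts, its mean is that of $-g\,g'^2=(2-\cos)\sin^2$.

\medskip

{\bf Claim 3:} given a drift $v$, a compact $A\subset\Omega$ and $\eps>0$, there are $C$ and $N_0$ with the following property. Let $N\ge N_0$, let $\zeta\in C_c^\infty(\R;[0,1])$, and let $\Phi$ be a ruled surface with direction in $A$. Let $\chi$ solve $D\chi=0$ with $\chi(0,t)=t$. Then there are $r_*>0$ and, for all large integers $n$, ruled surfaces $\tilde\Phi=\tilde\Phi_n$ such that $\dist(\tilde\Phi_n,\Phi)\to0$ as $n\to\infty$ and
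\begin{gather}
\big|\tilde a-a-N^{-1}\zeta(y)^s\,\psi(2\pi n\chi)\,v(a)\big|\le CN^{-4/3},\label{eq:step}\\
\dd(\tilde\nu_{x,r},\sigma_{\tilde a(x)})\le\eps\qquad\text{for all $x$ and all }r\le r_*.\label{eq:stepflat}
\end{gather}
The radius $r_*$ does not depend on $n$.

We have $\chi(y,t+1)=\chi(y,t)+1$, and $\partial_y\chi=0$ for large $|y|$. The function $\kappa=\partial_t\chi$ is positive, hence bounded above and away from zero. Put
\[
\rho=(2\pi n)^{-1/s},\qquad\vartheta=\rho^{-s}\chi,\qquad\text{so that}\qquad D\vartheta=0,\quad\partial_t\vartheta=\rho^{-s}\kappa .
\]
Below, $C$ depends only on $\K$, the drift and $A$. The constants in $O(\cdot)$ may also depend on $\Phi,\zeta,N$, but not on $n$ or $x$. We write $x'=x+(0,\tau)$ and denote by $\Delta$ the increment from $x$ to $x'$. For $|\tau|$ small, independently of $n$, we have $|\Delta\chi|\le2\kappa(x)|\tau|$. Hence, for every smooth periodic function $k$ and $0<i<s$,
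\begin{equation}\label{eq:holder}
\rho^i|\Delta k(\vartheta)|\le C_k\,\rho^i\min\{1,\rho^{-s}\kappa(x)|\tau|\}\le C_k(\kappa(x)|\tau|)^{i/s}.
\end{equation}

{\bf Case (S).} Define $\tilde\Phi=\Phi\cdot(f,0)$, where
\[
f=\rho\,\zeta\sqrt{\lambda/\kappa}\,\big(N^{-2/3}\cos\vartheta\ e(a)+2N^{-1/3}\sin\vartheta\ v(a)\big).
\]
Write $\Phi=(z,u)$. The $T$-component of its derivative is $\alpha=du-\frac12\omega(z,dz)$, and we have $\alpha(D)=0$, $\alpha(\partial_t)=\lambda$ and $Dz=a$. The corresponding form for $\tilde\Phi$ is
\[
\tilde\alpha=\alpha+\omega(dz,f)-\tfrac12\omega(f,df).
\]
Since $\omega(e,v)=0$, the term containing $d\vartheta$ drops out of $\omega(f,df)$, and so $\omega(f,df)=O(\rho^2)$. By~\eqref{eq:drift} we get $\tilde\lambda=\lambda+O(\rho)$ and
\[
\tilde c-c=-\frac{\tilde\alpha(D)}{\tilde\lambda}=\frac{\rho\,\zeta N^{-2/3}\cos\vartheta}{\sqrt{\lambda\kappa}}+O(\rho^2).
\]
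Moreover $Df=O(\rho)$, and
\[
\partial_t(z+f)=\rho^{-1}\zeta\sqrt{\lambda\kappa}\,\big(-N^{-2/3}\sin\vartheta\ e(a)+2N^{-1/3}\cos\vartheta\ v(a)\big)+O(1).
\]
Therefore $\tilde a=(D+(\tilde c-c)\partial_t)(z+f)$ is given by
\[
\tilde a=a+2N^{-1}\zeta^2\cos^2\vartheta\ v(a)-N^{-4/3}\zeta^2\cos\vartheta\sin\vartheta\ e(a)+O(\rho),
\]
which proves~\eqref{eq:step} for large $n$.

Next, $\Phi(x)^{-1}\Phi(x')=(\Delta z,\lambda(x)\tau+O(\tau^2))$ with $\Delta z=O(\tau)$. The group law shows that $\tilde\Phi(x)^{-1}\tilde\Phi(x')$ equals
\[
\Big(\Delta z+\Delta f,\ \ \lambda(x)\tau+O(\tau^2)+\tfrac12\omega(\Delta z,f(x)+f(x'))-\tfrac12\omega(f(x),f(x'))\Big).
\]
Using $\omega(e,v)=0$ again, we have $\omega(f(x),f(x'))=O(\rho^2\tau)$. The last coordinate is thus $\tilde\lambda(x)\tau+O(\tau^2+\rho|\tau|)$. By~\eqref{eq:holder}, $|\Delta f|\le CN^{-1/3}|\tau|^{1/2}+O(\tau)$. The left-hand side of~\eqref{eq:flat2} for $\tilde\Phi$ is therefore at most
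\begin{equation}\label{eq:vertS}
\big(CN^{-1/3}+O(|\tau|^{1/2}+\rho^{1/2})\big)|\tau|^{1/2}.
\end{equation}

{\bf Case (E).} Let $b=Dq$ and $\beta=N^{-1/3}\kappa^{-2/3}\zeta\,w(b)$, and write $g$ for $g(\vartheta)$. Following~\eqref{eq:engel}, define $\tilde\Phi=(y,\tilde q,\tilde p,t)$ by
\[
\tilde p=p+\rho^2\beta g,\qquad\tilde D=D+\rho^2\beta g\,\partial_t,\qquad\tilde q=\tilde D\tilde p .
\]
Since $\tilde D\vartheta=\rho^{-1}\beta\kappa g$, we obtain
\[
\tilde q=q+\rho\,\beta^2\kappa\,gg'+\rho^2S,\qquad S=g\,(\beta\,\partial_tp+D\beta)+\rho^2g^2\beta\,\partial_t\beta .
\]
Differentiating once more,
\[
\tilde D\tilde q=b+\beta^3\kappa^2g(gg')'+O(\rho)=b+N^{-1}\zeta^3w(b)^3\psi(\vartheta)+O(\rho),
\]
which proves~\eqref{eq:step} for large $n$. Here $\tilde\Phi(x)^{-1}\tilde\Phi(x')=(0,\Delta\tilde q,\Delta\tilde p,\tau)$, and~\eqref{eq:holder} gives
\[
|\Delta\tilde p|\le CN^{-1/3}|\tau|^{2/3}+O(\tau),\qquad|\Delta\tilde q|\le CN^{-2/3}|\tau|^{1/3}+O(|\tau|^{2/3}).
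\]
The left-hand side of~\eqref{eq:flat2} for $\tilde\Phi$ is therefore at most
\begin{equation}\label{eq:vertE}
\big(CN^{-1/6}+O(|\tau|^{1/6})\big)|\tau|^{1/3}.
\end{equation}

We conclude in the same way in both cases. As $n\to\infty$, we have $\dist(\tilde\Phi,\Phi)\to0$ and $\tilde c\to c$ uniformly. The perturbation is periodic in $t$ because $n$ is an integer, and it vanishes for large $|y|$. Fix a compact neighbourhood $A'$ of $A$ in $\Omega$, and let $\eta$ be given by Claim~2 for $A'$ and $\eps$. By~\eqref{eq:step}, $|\tilde a-a|\le C/N$. Choose $N_0$ so that $\tilde a$ lies in $A'$ and the terms $C/N$, $CN^{-1/3}$, $CN^{-1/6}$ above are less than $\eta/4$. By~\eqref{eq:vertS}, \eqref{eq:vertE} and the uniform continuity of $a$ and $\lambda$, there is $\delta>0$ such that $\tilde\Phi$ is $(\eta,\delta)$-flat for all large $n$. For large $n$ we also have $\gap(\tilde\Phi,\delta/2)\ge\frac12\gap(\Phi,\delta/2)$. Claim~2 now gives the injectivity of $\tilde\Phi$ and~\eqref{eq:stepflat}, with $r_*$ independent of $n$.

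\medskip

{\bf Claim 4:} let $\Phi$ be a ruled surface with direction $a$, and let $j\ge1$. If $N$ is large enough, Claim~3 can be applied $N$ times in succession, with $v=v_j$ and $\eps=\eps_j/2$, so that the resulting directions $a^1,\dots,a^N$ have the following properties. Each $a^i(x)$ is within $\eps_j$ of the $v_j$-orbit of $a(x)$, and
\[
|a^N(x)-\Psi^j_1(a(x))|\le\eps_j
\]
for all $x\in Q_j=[-j,j]\times[0,1]$ outside a set of measure $2^{-j}$. At each step, any sufficiently large $n$ may be used.

The set of all $\Psi^j_\tau(a(x))$ with $x\in\R^2$ and $|\tau|\le\max|\psi|$ is compact. Let $A$ be a compact neighbourhood of it in $\Omega$, and take $\zeta=1$ on $[-j,j]$. Denote by $n_i$ and $\chi_i$ the data of the $i$-th step, and set
\[
\psi_i=\psi(2\pi n_i\chi_i),\qquad\tau_i=N^{-1}\zeta^s(\psi_1+\dots+\psi_i),\qquad E_i=\sup_x|a^i(x)-\Psi^j_{\tau_i(x)}(a(x))|.
\]
As long as $a^{i-1}$ lies in $A$, estimate~\eqref{eq:step} gives
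\[
E_i\le(1+C/N)E_{i-1}+CN^{-4/3},\qquad E_0=0,
\]
with $C$ depending only on the drift and $A$. Thus $E_i\le C'N^{-1/3}$. For large $N$, induction shows that all the $a^i$ lie in $A$ and that the first assertion holds.

In the coordinates $(y,\chi_i)$ one sees that $\psi_i-1\to0$ weakly in $L^2(Q_j)$ as $n_i\to\infty$. Hence, for $n_i$ large, $|\int_{Q_j}(\psi_i-1)(\psi_l-1)|\le1/N$ for all $l<i$. It follows that
\[
\int_{Q_j}|\tau_N-1|^2\le\frac{2j\max|\psi-1|^2+1}{N}.
\]
For large $N$, the second assertion follows from Chebyshev's inequality and the bound on $E_N$.

\medskip

We can now finish the proof of Lemma~\ref{lem:main}. Start from $\Phi^0=\iota_{a_0}$ and apply Claim~4 for $j=1,2,\dots$ in turn. List all the surfaces so obtained as $\Phi^0,\Phi^1,\Phi^2,\dots$, with weights $\lambda^k$ and measures $\nu^k$. Let $j(k)$ be the stage at which $\Phi^k$ is produced, with $j(0)=1$.

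The frequencies are chosen as follows. Once $\Phi^k$ is known, the next application of Claim~3 provides a radius $r_k$ that does not depend on the next frequency. We may assume $r_k\le r_{k-1}/2$, where $r_{-1}=\infty$. Claim~1, applied to $\Phi^k$, $r_k$ and $\eps_{j(k)}/2$, then provides a tolerance $d_k>0$. We decrease it so that $d_k\le\frac13\gap(\Phi^k,2^{-k})$ and, for $k\geq1$, $d_k\le d_{k-1}/2$. Only now do we choose the frequency, so large that $\dist(\Phi^{k+1},\Phi^k)\le d_k/2$.

The pairs $(\Phi^k,\lambda^k)$ converge uniformly to a continuous pair $(\Phi,\lambda)$ with $\dist(\Phi,\Phi^k)\le d_k$ for every $k$. The map $\Phi$ is proper, being at bounded distance from $\iota_{a_0}$. We have $\gap(\Phi,2^{-k})>0$ for all $k$, so $\Phi$ is injective with uniformly continuous inverse. For $r_k\le r<r_{k-1}$, the measure $\nu_{x,r}$ is within $\eps_{j(k)}/2$ of $\nu^k_{x,r}$ by Claim~1. By~\eqref{eq:stepflat}, or trivially if $k=0$, the latter is within $\eps_{j(k)}/2$ of $\sigma_a$, where $a$ is the direction of $\Phi^k$ at $x$.

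Let $k_j$ be the last index of stage $j$, put $R_j=r_{k_j}$, and let $a_j$ be the direction of $\Phi^{k_j}$. Property~(i) follows from the estimate just proved and the first assertion of Claim~4. Property~(ii) follows from the second assertion, the Borel--Cantelli lemma and periodicity in $t$. Under the assumptions of~(iii), each perturbation is a right multiplication by a $\V$-valued map, so~(iii) holds as well. \qed

\end{document}
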